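\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\kt}{k[t^{\pm1}]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{im}

\title[Infinite tagged curves and definable subcategories]{Infinite tagged curves and definable subcategories of topological Fukaya categories}
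\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that tagged curves, possibly of infinite length, generate every definable subcategory of the derived category of the topological Fukaya category of a graded marked orbi-surface. The analogous statement holds for modules over all string and skew-gentle algebras. We determine the closed sets of the Ziegler spectrum of every string algebra, and we prove Prest's decidability conjecture for special biserial algebras and, in characteristic different from two, for skew-gentle algebras. We also show that non-geometric indecomposable pure-injective objects exist whenever the orbi-surface is hyperbolic or the string algebra is not domestic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{HKK17}, Haiden, Katzarkov, and Kontsevich prove that the indecomposable objects of the topological Fukaya category of a graded marked surface are curves with local systems. Cho and Kim \cite{CK24} construct the category for surfaces with $\Z/2\Z$-orbifold points; see also \cite{BSW24}, \cite{AP24}. They find that an arc ending at an orbifold point splits after idempotent completion, and that the summands are tagged arcs. These categories are perfect derived categories of graded skew-gentle algebras, whose indecomposable objects are described by curves in \cite{QZZ22}. So, once taggings are included, splitting idempotents does not lead out of the geometry.

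The next completion admits limits of objects, and here much less is known. The basic invariant is the Ziegler spectrum \cite{Zie84}, \cite{Kra02}. Its points are the indecomposable pure-injective objects. Its closed sets correspond to definable subcategories, which record the sets of morphisms that a cohomological functor can annihilate. It is computed for derived-discrete algebras in \cite{ALPP17}. Their surfaces are discs and annuli.

The same problem for modules over string algebras has a longer history. Ringel \cite{Rin95} attaches pure-injective modules to certain infinite words. Puninski and Prest \cite{PP16} prove that, together with band modules, these give all infinite-dimensional points when the algebra is domestic, that is, when it has finitely many bands. The topology in that case is studied in \cite{LPP18}. For non-domestic algebras there are results on one-sided words \cite{PP04}, on envelopes of string modules \cite{Har11}, and on $\Sigma$-pure-injective modules \cite{BC18}. To our knowledge, the closed sets have not been determined for any non-domestic string algebra.

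In this paper we solve the problem for closed sets in both settings. Let $\cF$ be the topological Fukaya category of a graded marked orbi-surface $(S,\mathsf M,O,\eta)$, and let $D(\cF)$ be its unbounded derived category. In Section \ref{sec:fukaya} we attach a {\em curve object} of $D(\cF)$ to each graded tagged curve with a local system. The curve may have infinite length and need not spiral.

\begin{thm}\label{thm:A}
Every definable subcategory of $D(\cF)$ is generated by the curve objects that it contains. In particular, for every cohomological functor $H$ from $\cF$ to vector spaces, there is a set of curve objects $X_j$ such that $H(f)=0$ if and only if $\Hom(f,X_j)=0$ for all $j$.
\end{thm}

This follows from a theorem on modules. The {\em geometric modules} in it are those given by finite, infinite, and periodic words (Definition \ref{defn:geometric}).

\begin{thm}\label{thm:B}
Every definable subcategory of modules over a string algebra, or over a skew-gentle algebra in characteristic different from $2$, is generated by the geometric modules that it contains.

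For a string algebra, the closed sets of the Ziegler spectrum are in bijection with the data $(Y,(Z_b))$ of Theorem \ref{thm:closed}. Here $Y$ is a closed shift-invariant set of words, and $Z_b$ is a closed subset of the Ziegler spectrum of $\kt$ for each periodic word $b$, subject to three explicit conditions.
\end{thm}

Prest conjectures in \cite{Pre88} that a finite-dimensional algebra is tame exactly when the first-order theory of its modules is decidable. Decidability is proved for the four subspace problem in \cite{Bau80} and for tubular algebras in \cite{Gre21}, where further history can be found. We are not aware of an earlier case of non-polynomial growth.

\begin{thm}\label{thm:C}
Let $k$ be a recursive algebraically closed field. The theory of modules over any special biserial $k$-algebra is decidable. If $\operatorname{char}k\neq2$, the same holds for any skew-gentle $k$-algebra.
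\end{thm}

This covers the Gelfand--Ponomarev algebras $k[x,y]/(xy,x^m,y^n)$, all gentle and Brauer graph algebras, and the group algebras of dihedral $2$-groups in characteristic $2$.

In the domestic case one first lists the points of the spectrum and then studies the topology. Our last theorem shows that curves do not supply such a list in general.

\begin{thm}\label{thm:D}
Every non-domestic string algebra has an indecomposable pure-injective module with no geometric pure submodule. If $\chi(S)-\frac12\#O<0$, then $D(\cF)$ has an indecomposable pure-injective object with no curve object as a pure subobject.
\end{thm}

Thus the theorem of Puninski and Prest characterizes domestic string algebras. We do not classify the non-geometric points.

Let us explain how we avoid them. Following Krause \cite{Kra01}, we replace a module $M$ by the ideal of maps between finite-dimensional modules that factor through powers of $M$. The filtrations of \cite{GP68} and \cite{Rin75} assign to $M$ a closed set of words. For each of these words, a map from the direct sum module to the direct product module factors through an ultrapower of $M$. Its matrix is infinite and unitriangular, and we cannot invert it. If the word is not periodic, however, we can correct it to the identity on any finite set of entries, and this is all that the ideal detects. Periodic words are treated by restriction to quivers of type $\tilde A$.

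\begin{example}
Let $\Lambda=k[x,y]/(xy,x^3,y^3)$. Every concatenation of $a=xy^{-1}$ and $c=x^2y^{-1}$ is a word. We consider three closed sets $Y$ of such words.
\begin{itemize}
\item[(a)] Let $Y$ consist of $\cdots aaa\cdots$. The definable subcategories with support $Y$ correspond to the non-empty closed sets of $\kt$-modules.
\item[(b)] Let $Y$ be the closure of $\cdots aacaa\cdots$. Now they correspond to the closed sets which contain $k(t)$.
\item[(c)] Let $Y$ be given by the Fibonacci subshift on $a$ and $c$. Exactly one definable subcategory has support $Y$, and all its nonzero modules are elementarily equivalent. The modules of Theorem \ref{thm:D} lie in subcategories of this kind.
\end{itemize}
\end{example}

\section*{Organization}
Section \ref{sec:prelim} collects what we need on definable subcategories and words. In Section \ref{sec:geometric}, we define geometric modules and decide when they belong to a given definable subcategory. Theorems \ref{thm:B}, \ref{thm:A}, \ref{thm:D}, and \ref{thm:C} are proved in Sections \ref{sec:class}, \ref{sec:fukaya}, \ref{sec:exotic}, and \ref{sec:decide}, in this order.

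\section*{Convention}
The field $k$ is algebraically closed. Its characteristic is not $2$ when an involution is present, and it is $0$ for Fukaya categories, as in \cite{CK24}. The algebras in the theorems above are finite-dimensional, but modules may have any dimension. Surfaces are connected. Maps are composed from right to left.

\section{Definable subcategories and words}\label{sec:prelim}
In this section, we recall definable subcategories, string and band modules, and the functorial filtrations. We then define the support of a module.

\subsection{Definable subcategories}
Let $R$ be a small $k$-category whose representable left and right modules are finite-dimensional, for example a finite-dimensional algebra. A functor $\Mod R\to\Mod k$ is {\em coherent} if it is the cokernel of $\Hom(f,-)$ for a map $f$ of finite-dimensional modules. Coherent functors are closed under kernels and cokernels, and they commute with direct sums and products. A subcategory is {\em definable} if it is the common zero locus of a set of coherent functors. We write $\gen M$ for the smallest definable subcategory containing $M$. The following facts can be found in \cite{Pre09}.
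\begin{itemize}
\item[(D1)] A definable subcategory is generated by its indecomposable pure-injective modules. The resulting sets of modules are the closed sets of the {\em Ziegler spectrum}. The closed set of $M\oplus M'$ is the union of those of $M$ and $M'$.
\item[(D2)] $\gen M$ consists of the pure submodules of reduced powers of $M$. It is also generated by the pure-injective envelope of $M$. A finite-dimensional indecomposable module in $\gen M$ is a direct summand of $M$.
\item[(D3)] A definable subcategory $\cD$ is a full subcategory of a locally coherent Grothendieck category in the following way. The injective objects are the pure-injective modules of $\cD$, a map in $\cD$ is a monomorphism exactly when it is a pure embedding, and each coherent functor is represented on $\cD$ by a finitely presented object.
\end{itemize}

For finite-dimensional modules $C$ and $D$, let $\cI_M(C,D)$ be the span of all composites $C\to M\to D$. The ideal of a direct sum is the sum of the ideals. The next lemma is a form of the correspondence in \cite{Kra01}.

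\begin{lemma}\label{lem:ideal}
For each coherent functor $F$, there are $C$, $D$, and a linear form $\tau$ on $\Hom(C,D)$ such that $F(M)=0$ if and only if $\tau$ vanishes on $\cI_M(C,D)$. Moreover, $N\in\gen M$ if and only if $\cI_N\subseteq\cI_M$.
\end{lemma}
\begin{proof}
A coherent functor is a quotient of some $\Hom(C,-)$ and a subfunctor of some $D^*\otimes_R-$. So it is the image of the map $f\mapsto(1\otimes f)\tau$ for some $\tau\in D^*\otimes_RC=\Hom(C,D)^*$. Conversely, this image is coherent for every $\tau$. The first claim follows from $(D^*\otimes_RM)^*=\Hom(M,D)$. The second follows because a subspace of $\Hom(C,D)$ is determined by its annihilator.
\end{proof}

\subsection{Words}
Let $\Lambda=kQ/I$ be a string algebra \cite{BR87}. We allow $Q$ to be infinite, provided that only finitely many nonzero paths start or end at each vertex. The ideal $I$ is generated by paths. The ends of arrows at each vertex can be divided into two {\em sides}, so that a side has at most one incoming arrow $\alpha$ and at most one outgoing arrow $\beta$, and $\beta\alpha\in I$ if it has both. We fix such a division.

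A {\em word} is a map of quivers $y:L\to Q$, where the underlying graph of $L$ is a finite, half-infinite, or infinite line. We require that no path is sent into $I$, and that two arrows with a common source or a common target have distinct images. The arrows of $L$ at a vertex then lie on different sides. We call $y$ {\em periodic} if $\Aut(y)\neq1$. In that case $\Aut(y)\cong\Z$, and $\ov L=L/\Aut(y)$ is an acyclic quiver of type $\tilde A$.

A {\em pointed word} is a pair $(y,i)$ with $i$ a vertex of $L$, up to isomorphism. It has one {\em ray} on each side of $y(i)$. A ray is the sequence of arrows read away from $i$, followed by the symbol ``stop'' if it is finite. We order the rays on a given side lexicographically by the rule
$$\text{incoming arrow}<\text{stop}<\text{outgoing arrow}.$$
For pointed words at the same vertex, $x\geq x'$ means that the inequality holds for both rays. The pointed words at a vertex form a compact space, in which two words are close if they agree far from the base point.

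Let $M(y)$ be the module with basis the vertices of $L$, on which the arrows act as they do in $L$. Replacing the direct sum by the product at each vertex of $Q$ gives a module $\ov M(y)$. It is the dual of a module and hence pure-injective. For a periodic word $b$, a $\kt$-module $V$ is the same as a representation of $\ov L$ with bijective arrows. Its push-forward to $Q$ is the {\em band module} $B(b,V)$.

An {\em overlap} of $y$ and $y'$ is a connected component of $L\times_QL'$, where we use $\ov L$ in place of $L$ for band modules. The relation $(y,i)\geq(y',i')$ holds at all vertices of an overlap or at none. In the first case we say that $y$ lies {\em above} $y'$ along the overlap. An overlap is a cycle only if it is the diagonal of a periodic word.

\begin{lemma}[{\cite{CB89}, \cite{Kra91}}]\label{lem:graph}
Write a homomorphism from $M(y)$ or $B(y,V)$ to $\ov M(y')$ or $B(y',V')$ as a block matrix indexed by pairs of vertices. Its part on each overlap is a homomorphism, and this part is zero unless $y$ lies above $y'$. In that case the part is determined by any one of its blocks. This block is an arbitrary linear map, except on a cycle, where it is an arbitrary $\kt$-linear map.
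\end{lemma}

Indeed, commuting with an arrow either identifies two adjacent blocks of an overlap or forces a block at one of its ends to vanish. So no finiteness assumption is needed. The map $M(y)\to M(y')$ with entries $1$ on a single overlap is called a {\em graph map}. A composite of graph maps is a graph map or zero. Every finite-dimensional $\Lambda$-module is a direct sum of modules $M(y)$ and $B(b,k[t]/(t-\lambda)^n)$ with $y$ finite and $\lambda\in k^\times$ \cite{BR87}.

\subsection{Windows and supports}
Let $M$ be a module, and let $p$ be a finite initial segment of a ray at $v$. Let $\alpha$ and $\beta$ be the incoming and outgoing arrows on its side, where a missing arrow is read as zero. We define subspaces $p^-\subseteq p^+$ of $M_v$. They are $0\subseteq M_v$ for the empty segment and $\im\alpha\subseteq\ker\beta$ for ``stop''. For longer segments, put
$$(\alpha p)^\pm=\alpha(p^\pm),\qquad(\beta p)^\pm=\beta^{-1}(p^\pm).$$
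By induction, the rays truncated after $n$ symbols index the successive steps of a finite filtration of $M_v$, in their lexicographic order. Increasing $n$ refines the filtration.

A {\em window} $U=(p,q)$ is a pair of segments on the two sides of $v$. We also write $U$ for the open and closed set of pointed words which extend it. It defines the coherent functor
$$F_U(M)=(p^+\cap q^+)/\big(p^+\cap q^+\cap(p^-+q^-)\big).$$
These are the bigraded pieces of the two filtrations. For a string or band module, $F_U$ is the part given by the vertices whose pointed words lie in $U$.

A {\em dual pair} along $U$ consists of vectors $m_i$ and linear forms $\mu_i$ on $M$, indexed by the vertices of the window, with the following properties. For each arrow $\gamma:i\to j$ of the window, $\gamma m_i=m_j$ and $\mu_j\gamma=\mu_i$. At a stop, $\beta m_i=0$ and $\mu_i\alpha=0$. Finally, $\mu_i(m_i)=1$. By the definition of $p^\pm$ and $q^\pm$, a dual pair exists if and only if $F_U(M)\neq0$. So this condition does not depend on the base point, and it fails if the window contains a path of $I$.

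\begin{defn}
The {\em support} $Y(M)$ is the set of pointed words $x$ such that $F_U(M)\neq0$ for every window $U$ containing $x$.
\end{defn}

The support depends only on $\gen M$. It is closed and {\em shift-invariant}, which means that it is stable under change of base point. By K\"onig's lemma, $F_U(M)\neq0$ if and only if $U$ meets $Y(M)$.

\begin{lemma}\label{lem:box}
Suppose that a composite $M(y)\to M\to\ov M(y')$ has a nonzero entry at $(i,i')$. Then there is $x\in Y(M)$ with $(y',i')\leq x\leq(y,i)$.
\end{lemma}
\begin{proof}
The entry is $\mu(m)$, where $m$ is the image of the basis vector $i$ and $\mu$ is the coordinate $i'$ of the second map. Let $(p,q)$ and $(p',q')$ be the truncations of $(y,i)$ and $(y',i')$ after $n$ symbols. Then $m\in p^+\cap q^+$, and $\mu$ vanishes on $(p')^-+(q')^-$. Two finite filtrations of a vector space have a common splitting. Since $\mu(m)\neq0$, there is a window $U$ between $(p',q')$ and $(p,q)$ with $F_U(M)\neq0$. This holds for all $n$, and K\"onig's lemma gives $x$.
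\end{proof}

\section{Geometric modules}\label{sec:geometric}
In this section, we attach modules to words and give criteria for them to lie in $\gen M$.

\subsection{Taggings and completions}
Let $G$ be trivial or $\{1,\iota\}$. Suppose that it acts on $(Q,I)$, freely on arrows, and let $R=\Lambda G$ be the skew group algebra. Its modules are the $G$-equivariant $\Lambda$-modules. Every skew-gentle algebra is Morita equivalent to such an $R$, with $\Lambda$ gentle \cite{GP99}. We write $\Ind$ and $\Res$ for induction and restriction between $\Lambda$ and $R$.

For a word $y$, let $\Pi_y$ be the group of pairs $(s,g)\in\Aut(L)\times G$ with $ys=gy$. If $y$ is periodic, then $\Pi_y$ is $\Z$ or the infinite dihedral group $D_\infty$. Otherwise, $\Pi_y$ is trivial or has order two. In the last case it fixes a vertex $o$ of $L$, and we call $y$ {\em symmetric}.

Let $y$ be non-periodic. An infinite end of $L$ is called a {\em tail}. It is {\em periodic} if it lies in an overlap with a periodic word $b$. It is {\em expanding} if, in addition, $y$ lies above $b$ along this overlap. Following \cite{Rin95}, let
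$$M(y)\subseteq N(y)\subseteq\ov M(y)$$
be the submodule of vectors which have finite support along each tail that is not expanding.

\begin{defn}\label{defn:geometric}
Let $y$ be a word and $V$ an indecomposable pure-injective $k\Pi_y$-module. The associated {\em geometric module} is
$$N(y,V)=\begin{cases}\Ind N(y)\otimes_{k\Pi_y}V&\text{if $y$ is not periodic,}\\ \Ind M(y)\otimes_{k\Pi_y}V&\text{if $y$ is periodic.}\end{cases}$$
\end{defn}

For $G=1$, these are the modules $N(y)$ and $B(b,V)$. For a symmetric word, $V$ is one of two characters. It selects an idempotent of $\Ind N(y)$, just as a tagging does in \cite{CK24}.

For periodic $b$, the module $N(b,V)$ is pure-injective, because $N(b,-)$ preserves direct sums and products. By Lemma \ref{lem:graph}, its endomorphisms are triangular matrices of finite size whose diagonal part is given by $\End(V)$. So it is also indecomposable.

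\subsection{Non-periodic words}
Fix a non-periodic word $y$ and put $N=N(y,V)$. As a $\Lambda$-module, $N$ is $N(y)$ or $N(y)\oplus N(\iota y)$, and in the second case $\iota y\not\cong y$. Hence distinct basis vectors have distinct pointed words. Let $N_0\subseteq N\subseteq\ov N$ be the corresponding direct sum and direct product. A map to or from a finite-dimensional module has {\em finite support} if it involves only finitely many coordinates of $\ov N$.

\begin{lemma}\label{lem:finite}
The space $\cI_N(C,D)$ is spanned by composites of maps $C\to N_0$ and $\ov N\to D$ of finite support.
\end{lemma}
\begin{proof}
Suppose that a linear form $\tau$ does not vanish on $\cI_N(C,D)$. Then $(1\otimes f)\tau\neq0$ in $D^*\otimes_RN$ for some $f:C\to N$. We must find a composite of the stated kind on which $\tau$ is nonzero.

As a vector space, $N=N_c\oplus N_d$, where $N_c$ is the product over the expanding tails and $N_d$ is the sum over the other vertices. Give $N_c$ the product topology, which is linearly compact, and $N_d$ the discrete topology. A presentation of $D^*$ expresses $D^*\otimes_RN$ as the cokernel of a finite matrix over $R$ acting on $N$. If we omit finitely many coordinates of the source, this matrix preserves the decomposition. Its image is therefore the sum of a linearly compact subspace of the first summand, a subspace of the second, and a finite-dimensional space. In particular it is closed. So a continuous linear form on the cokernel detects $(1\otimes f)\tau$. In other words, there is a continuous homomorphism $g:N\to D$ with $\tau(gf)\neq0$.

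Decompose $f$ and $g|_{N_0}$ by Lemma \ref{lem:graph}. Suppose that $f$ has a nonzero part on an infinite overlap. Then a periodic word lies above a tail, so this tail is not expanding. But $f$ has finite support along such a tail, which is a contradiction. Likewise, a nonzero part of $g$ on an infinite overlap would run along an expanding tail, which contradicts continuity.

We group the parts into $G$-orbits. This gives $f=\sum f_a$ and $g|_{N_0}=\sum g_b$, where $f_a$ and $g_b$ are $R$-linear of finite support. The first sum converges in $N$, so $\tau(gf_a)\neq0$ for some $a$. Only finitely many $g_bf_a$ are nonzero, so $\tau(g_bf_a)\neq0$ for some $b$.
\end{proof}

Choose a base point $o$ of $y$, taking the fixed vertex if $y$ is symmetric. Let $U_n$ be the window of $(y,o)$ with at most $n$ symbols on each side. If $y$ is not symmetric, put $F_n=F_{U_n}\circ\Res$. If it is symmetric, then $\iota$ acts on $F_{U_n}\circ\Res$, and we let $F_n$ be the $V$-isotypic part.

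\begin{prop}\label{prop:sandwich}
We have $N(y,V)\in\gen M$ if and only if $F_n(M)\neq0$ for infinitely many $n$. In particular, for $G=1$, we have $N(y)\in\gen M$ if and only if $y\in Y(M)$.
\end{prop}
\begin{proof}
The condition is necessary because $F_n(N)\neq0$ for all $n$.

Conversely, choose dual pairs in $M$ along $U_n$ for infinitely many $n$. In the symmetric case, choose them to transform by $V$. Let $M'$ be an ultrapower of $M$ for a non-principal ultrafilter on these $n$. The classes of the vectors define a homomorphism $M(y)\to M'$. The linear forms take values in the ultrapower of $k$. We compose them with a linear retraction onto $k$ and obtain a homomorphism $M'\to\ov M(y)$. Both maps are equivariant if $y$ is symmetric, and otherwise we extend them equivariantly. The result is an $R$-linear composite
$$h:N_0\longrightarrow M'\longrightarrow\ov N$$
whose diagonal entries are $1$.

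Let $\Omega$ be a finite $G$-stable set of basis vectors. We claim that there is an endomorphism $a$ of $N_0$ such that $ha$ agrees with the identity on $\Omega\times\Omega$. Let $\Gamma$ be the finite set of graph maps which have an entry in $\Omega\times\Omega$. Consider the linear operator on $k\Gamma$ which sends $a$ to the part of $ha$ on the overlaps of $\Gamma$. It sends $\gamma\in\Gamma$ to $\gamma$ plus a combination of maps $\gamma'\gamma$, where $\gamma'$ is a non-diagonal graph map. Such a $\gamma'$ strictly lowers the pointed word of each basis vector that it does not kill. Thus no sequence of these compositions returns to $\gamma$, and the operator is unipotent. We can therefore solve for $a$. Averaging over $G$ makes $a$ equivariant and preserves the condition on $\Omega\times\Omega$.

Now let $f:C\to N_0$ and $g:\ov N\to D$ have support in $\Omega$. Then $gf=ghaf$ factors through $M'$. By Lemma \ref{lem:finite}, we get $\cI_N\subseteq\cI_{M'}$. Lemma \ref{lem:ideal} and (D2) give $N\in\gen{M'}\subseteq\gen M$.
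\end{proof}

\subsection{Periodic words}
In this subsection $G=1$. The indecomposable pure-injective $\kt$-modules are $k[t]/(t-\lambda)^n$, the Pr\"ufer modules $P_\lambda$, the adic modules $A_\lambda=k[[t-\lambda]]$, and $k(t)$, where $\lambda\in k^\times$. Fix a periodic word $b$. We use the following description of the Ziegler spectrum of $k\ov L$ from \cite{Pre98}, \cite{Rin98}.
\begin{itemize}
\item[(A1)] The points are the above $\kt$-modules, which form a closed set, and the modules $N(w)$ of the finite and half-infinite words $w$ in $\ov L$. Every pure-injective module is the envelope of a direct sum of points.
\item[(A2)] The module $k[t]/(t-\lambda)^n$ has nonzero maps only to $P_\lambda$, to preinjective modules, and to its own tube. It receives nonzero maps only from $A_\lambda$, from preprojective modules, and from its own tube.
\item[(A3)] The closure of a set of modules $N(w)$ contains $P_\lambda$ (resp.\ $A_\lambda$) if and only if infinitely many of them are preinjective (resp.\ preprojective). It contains $k(t)$ if and only if the set is infinite or includes an infinite word. It contains no $k[t]/(t-\lambda)^n$.
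\end{itemize}
A finite word is preinjective if $\ov L$ continues it by outgoing arrows at both ends. All arrows then act surjectively. Dually, all arrows act injectively on a preprojective module.

Let $b^*$ and $b_*$ be restriction and push-forward along $\ov L\to Q$. For a representation $Z$ of $\ov L$, we have
\begin{equation}\label{eq:adj}
\begin{aligned}
\Hom(b_*Z,M)&=\Hom(Z,b^*M)&&\text{if the arrows of $Z$ are surjective,}\\
\Hom(M,b_*Z)&=\Hom(b^*M,Z)&&\text{if the arrows of $Z$ are injective.}
\end{aligned}
\end{equation}
To see the first equality, let $\beta$ be an arrow starting at $b(i)$ which does not lift to $i$. The arrow of $\ov L$ on the same side is an incoming arrow $\alpha$, and $\beta\alpha=0$. So $\beta$ kills the image of $Z_i$, as required. The second equality is dual.

\begin{lemma}\label{lem:band}
Let $V$ be a pure-injective $\kt$-module. If $V$ is a direct summand of $b^*M$, then $B(b,V)$ is a direct summand of $M$. Moreover, $V\in\gen{b^*M}$ if and only if $B(b,V)\in\gen M$.
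\end{lemma}
\begin{proof}
By \eqref{eq:adj}, a splitting gives maps $B(b,V)\to M\to B(b,V)$ whose composite has identity diagonal blocks. It is invertible by Lemma \ref{lem:graph}. The second claim now follows from (D2), since $b^*$ preserves reduced powers and pure embeddings, and $V$ is a summand of $b^*B(b,V)$.
\end{proof}

\begin{lemma}\label{lem:dense}
The following hold.
\begin{enumerate}
\item If $b$ is a non-isolated point of a closed shift-invariant set $Y$, then $Y$ contains a non-periodic word with a tail along $b$.
\item If $M$ is indecomposable pure-injective and is not a band module, then non-periodic words are dense in $Y(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take words of $Y$ which follow $b$ for longer and longer stretches before they leave it. Move the base points to the places where they leave, and pass to a convergent subsequence. The limit shares one ray with $b$ but not the other, so it is not periodic.

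Moving the base point along this tail gives a sequence converging to $b$. So for (2), it suffices to show that no periodic $b\in Y(M)$ is isolated. Suppose that $b$ is isolated. Choose $n$ such that every word of $Y(M)$ which follows $b$ along $n$ arrows is $b$. At any vertex of $\ov L$, let $p$ be the segment of length $n$ of one ray of $b$. Only the continuation by $b$ on the other side gives a nonzero window functor. Hence
$$p^+\subseteq p^-+\im\alpha\qquad\text{or}\qquad p^+\cap\ker\beta\subseteq p^-,$$
according as $b$ continues by an incoming arrow $\alpha$ or an outgoing arrow $\beta$. These conditions involve only $b^*M$ and pass to its summands. They fail at an end of $N(w)$ when $w$ has length at least $n$.

On the other hand, $p^+\neq p^-$ on the pure-injective module $b^*M$. By (A1) and (D2), the same holds on an indecomposable summand. This summand cannot be a module $N(w)$, so it is a $\kt$-module. Then $M$ is a band module by Lemma \ref{lem:band}, a contradiction.
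\end{proof}

\section{Classification of definable subcategories}\label{sec:class}
In this section, we prove Theorem \ref{thm:B}. We first treat string algebras and then add the involution.

\begin{thm}\label{thm:string}
Every definable subcategory of $\Mod\Lambda$ is generated by its geometric modules.
\end{thm}
\begin{proof}
By (D1), it suffices to consider $\gen M$ with $M$ indecomposable pure-injective. We may assume that $M$ is not a band module. By (D2) and Lemma \ref{lem:band}, no $\gen{b^*M}$ then contains a module $k[t]/(t-\lambda)^n$.

Let $\cJ$ be the sum of the ideals $\cI_N$ over all geometric $N\in\gen M$. By Lemma \ref{lem:ideal}, we have to show that each composite
$$C\xrightarrow{\ f\ }M\xrightarrow{\ g\ }D$$
lies in $\cJ$, where $C$ and $D$ are finite-dimensional and indecomposable.

\textbf{Step 1.} Suppose that $C$ and $D$ are string modules. Let $\gamma$ be a graph map which occurs in $gf$, and let $x_C\geq x_D$ be the pointed words at one of its entries. The set of $x$ with $x_D\leq x\leq x_C$ is open, because $x_C$ and $x_D$ are finite. It meets $Y(M)$ by Lemma \ref{lem:box}. By Lemma \ref{lem:dense}, it contains a non-periodic $(y,i)\in Y(M)$. Then $\gamma$ is the composite of the graph maps $C\to N(y)\to D$ through $i$. Since $N(y)\in\gen M$ by Proposition \ref{prop:sandwich}, we get $\gamma\in\cJ$. Thus $gf\in\cJ$.

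\textbf{Step 2.} In general, $gf$ has no part on a cycle. Indeed, for $C=B(b,V)$ and $D=B(b,V')$, that part is a composite $V\to b^*M\to V'$. By (D1) and Lemma \ref{lem:ideal}, it factors through a sum of points of $\gen{b^*M}$. It vanishes by (A2) and the first paragraph. So $gf$ is a sum of parts on finite overlaps.

\textbf{Step 3.} Let $C=B(b,V)$ with $V=k[t]/(t-\lambda)^n$. Suppose first that $P_\lambda\in\gen{b^*M}$. Each linear map on $V$ extends along $V\subseteq P_\lambda$. By Step 2 and Lemma \ref{lem:graph}, $gf$ factors through $B(b,P_\lambda)$. So $gf\in\cJ$ by Lemma \ref{lem:band}.

Suppose now that $P_\lambda\notin\gen{b^*M}$. By (A2) and (A3), only finitely many points of $\gen{b^*M}$ receive a nonzero map from $V$, and they are all preinjective. Choose a map $V\to E$ to a finite sum of them through which every map from $V$ to one of them factors. The cokernel of $\Hom(E,-)\to\Hom(V,-)$ is coherent and vanishes on all points of $\gen{b^*M}$. So it vanishes on $b^*M$. By \eqref{eq:adj}, $f$ factors through $b_*E$, which is a finite sum of string modules.

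\textbf{Step 4.} Let $D=B(b,V')$ with $V'=k[t]/(t-\lambda)^n$. If $A_\lambda\in\gen{b^*M}$, we lift the blocks of $gf$ along the surjection $A_\lambda\to V'$. This shows that $gf$ factors through $B(b,A_\lambda)$ and lies in $\cJ$. Otherwise, only finitely many points of $\gen{b^*M}$ map nontrivially to $V'$, and they are preprojective. Choose $E'\to V'$ from a finite sum of them through which all these maps factor. The map $\Hom(Z,E')\to\Hom(Z,V')$ is onto exactly when the kernel of $(V')^*\otimes Z\to(E')^*\otimes Z$ vanishes. This kernel is coherent in $Z$, so the map is onto for $Z=b^*M$. Hence $g$ factors through the sum of string modules $b_*E'$.

By Steps 3 and 4, either $gf\in\cJ$, or both $f$ and $g$ factor through finite sums of string modules. In the second case Step 1 applies.
\end{proof}

\begin{thm}\label{thm:closed}
The definable subcategories of $\Mod\Lambda$ are in bijection with the following data: a closed shift-invariant set $Y$ of pointed words and, for each periodic word $b$, a closed subset $Z_b$ of the Ziegler spectrum of $\kt$, such that
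\begin{enumerate}
\item $Z_b\neq\emptyset$ if and only if $b\in Y$;
\item $k(t)\in Z_b$ if $b$ is a non-isolated point of $Y$;
\item if $b$ lies above (resp.\ below) words of $Y$ along arbitrarily long finite overlaps, then $Z_b$ contains all $P_\lambda$ (resp.\ all $A_\lambda$).
\end{enumerate}
The corresponding subcategory is generated by the $N(y)$ with $y\in Y$ non-periodic and the $B(b,V)$ with $V\in Z_b$.
\end{thm}
\begin{proof}
To $\gen M$ we assign $Y=Y(M)$ and $Z_b=\{V:V\in\gen{b^*M}\}$. By Proposition \ref{prop:sandwich} and Lemma \ref{lem:band}, the geometric modules in $\gen M$ are exactly those in the statement. So the assignment is injective by Theorem \ref{thm:string}.

The restriction under $b^*$ of a geometric module splits according to its overlaps with $b$. A cycle contributes the local system $V$. Every other overlap $w$ contributes copies of $N(w)$, and the whole is obtained from these pieces by direct sums and products. A finite overlap is preinjective if $b$ lies above along it, and preprojective if $b$ lies below. Thus (2) and (3) follow from (A3) and Lemma \ref{lem:dense}(1). By Theorem \ref{thm:string}, the words of the geometric modules of $\gen M$ are dense in $Y$. So $Z_b\neq\emptyset$ for isolated $b\in Y$ as well, and (1) follows.

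Conversely, take any data as in the statement, and let $M$ be the sum of the listed modules. Then $Y(M)=Y$ by (1). The closed set of $b^*M$ is the union of $Z_b$ and the closure of the modules $N(w)$ of overlaps. By (A3), (2), and (3), this closure contains no $\kt$-module outside $Z_b$. Hence $M$ has the given data.
\end{proof}

\begin{thm}\label{thm:skew}
Every definable subcategory of $\Mod\Lambda G$ is generated by its geometric modules.
\end{thm}
\begin{proof}
Let $G$ have order two, and let $\sigma$ be the twist by its sign character, so that $\Ind\Res M=M\oplus\sigma M$. For a definable subcategory $\cD$, let $\cD_0$ be the one generated by its geometric modules.

First suppose that $\sigma\cD=\cD$. The subcategory $\Ind^{-1}(\cD)$ is definable and contains $\Res\cD$. The induction of a geometric $\Lambda$-module is a sum of at most two geometric modules. So Theorem \ref{thm:string} gives $\Ind^{-1}(\cD)=\Ind^{-1}(\cD_0)$. Hence $M\oplus\sigma M\in\cD_0$ for all $M\in\cD$, and $\cD=\cD_0$.

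For general $\cD$, we identify definable subcategories with closed sets. A geometric module in $\gen{M\oplus M'}$ lies in $\gen M$ or in $\gen{M'}$. For non-periodic words this follows from Proposition \ref{prop:sandwich}, and for periodic words from (D1). We apply the first case to $\cD\cup\sigma\cD$ and $\cD\cap\sigma\cD$ and get
$$\cD\cup\sigma\cD=\cD_0\cup\sigma\cD_0,\qquad\cD\cap\sigma\cD\subseteq\cD_0.$$
Therefore $\cD=\cD_0\cup(\cD\cap\sigma\cD_0)=\cD_0$.
\end{proof}

This completes the proof of Theorem \ref{thm:B}.

\section{Topological Fukaya categories of orbi-surfaces}\label{sec:fukaya}
In this section, we define curve objects and prove Theorem \ref{thm:A}.

\subsection{Curve objects}
Let $\tilde S$ be the branched double cover of $S$ used in \cite{CK24}, with deck group $G$. If $O=\emptyset$, we take $\tilde S=S$ and $G=1$. Let $\tilde\cF$ be the Fukaya category of $\tilde S$. By \cite[Theorem 1.4 and Section 6]{CK24}, $\cF$ is Morita equivalent to the skew group category of $\tilde\cF$. So $D(\cF)$ is the derived category of equivariant $\tilde\cF$-modules, and its morphisms are the invariant morphisms of $D(\tilde\cF)$.

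Choose a $G$-invariant graded arc system which includes the arcs parallel to the unmarked boundary components and cuts the rest of $\tilde S$ into triangles. To obtain one, start from an invariant system with these arcs, add a diameter to each invariant polygon, and triangulate the other polygons in pairs. (A disc with at most two markings has no triangles; the arguments below still apply.)

We define a gentle category $\Lambda=kQ/I$. Its vertices are the pairs $(\gamma,n)$ of an arc and an integer. A corner $\theta:\gamma\to\gamma'$ of a triangle gives arrows $(\gamma',n)\to(\gamma,n+|\theta|)$. The relations are the composites of two consecutive corners of one triangle. The sides of a vertex are the two sides of the arc. Nonzero paths run along boundary markings, so their lengths are bounded. Since $\iota$ cannot preserve a triangle, $G$ acts freely on arrows. Taking cohomology at the arcs defines a functor
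$$\Phi:D(\cF)\longrightarrow\Mod\Lambda G,\qquad(\Phi X)_{(\gamma,n)}=H^nX(\gamma).$$
Let $\cE$ be the definable subcategory of modules whose long sequence around each triangle is exact.

\begin{prop}\label{prop:phi}
The functor $\Phi$ is full, reflects isomorphisms, and has essential image $\cE$.
\end{prop}
\begin{proof}
First let $G=1$. By \cite[Theorem 3.1]{HKK17}, the Fukaya category is the homotopy colimit of the categories of the triangles, glued along those of the arcs. An object $X$ of $D(\cF)$ is therefore given by objects $X_\Delta$ of the derived category of the quiver $A_2$, one for each triangle, and isomorphisms in $D(k)$ along the interior arcs. There is an exact sequence
$$\prod_\gamma\Hom^{-1}(X(\gamma),X'(\gamma))\to\Hom(X,X')\to\prod_\Delta\Hom(X_\Delta,X'_\Delta)\to\prod_\gamma\Hom(X(\gamma),X'(\gamma)),$$
where $\gamma$ runs over the interior arcs. The image of the first map is an ideal of square zero.

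The derived category of $A_2$ is equivalent to the category of long exact sequences of vector spaces. Indeed, on both sides every object is a sum of indecomposables, the indecomposables correspond to the sequences $k\xrightarrow{\sim}k$, and the maps between them agree. Also, $D(k)$ is the category of graded vector spaces. So $\Phi$ is full, has image $\cE$, and has square-zero kernel.

Taking $G$-invariants is exact, so $\Phi$ is full with square-zero kernel in general. Each $Z\in\cE$ is a summand of $\Ind\Res Z$, which lies in the image. The corresponding idempotent lifts to $D(\cF)$ and splits there.
\end{proof}

A word in $Q$ is the sequence of crossings of a graded curve on $\tilde S$ with the arcs, without backtracking. The module $N(y,V)$ lies in $\cE$ exactly when $y$ never stops inside a triangle. This means that each end of the curve reaches the boundary or continues forever.

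\begin{defn}
A {\em curve object} is an object $X\in D(\cF)$ such that $\Phi X$ is geometric.
\end{defn}

By Proposition \ref{prop:phi}, each such curve $y$ and each $V$ determine a curve object up to isomorphism. When $\Pi_y$ has order two, the image of the curve in $S$ ends at an interior marking, and $V$ is its tagging. When $\Pi_y=\Z$, it is a closed curve with local system $V$. When $\Pi_y=D_\infty$, it joins two interior markings, and the four characters of $D_\infty$ are its four taggings.

\subsection{Definable subcategories}
Following \cite{Kra02}, a subcategory of $D(\cF)$ is {\em definable} if it is given by conditions $\Hom(f,X)=0$, for a set of morphisms $f$ of $\cF$. Write $H_X$ for the restriction of $\Hom(-,X)$ to $\cF$. The injective envelope of a cohomological functor $H$ on $\cF$ is of the form $H_E$, with $E$ pure-injective. The embedding $H\to H_E$ is pure, and both functors annihilate the same morphisms \cite{Kra02}, \cite{Pre09}.

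The next lemma is Prest's principle for functors which are full on pure-injectives \cite{Pre97}. We include the argument.

\begin{lemma}\label{lem:transfer}
We have $X\in\gen{X'}$ if and only if $\Phi X\in\gen{\Phi X'}$.
\end{lemma}
\begin{proof}
Preimages of definable subcategories under $\Phi$ are definable, which gives one implication. For the other, we may replace $X$ by its pure-injective envelope. Since $\Phi$ preserves sums and products, $\Phi X$ is pure-injective. By (D2), it is a summand of a reduced power of $\Phi X'$. The same reduced power of $H_{X'}$ is cohomological, and its injective envelope is $H_E$ for some $E\in\gen{X'}$. So $\Phi X$ is a summand of $\Phi E$. By Proposition \ref{prop:phi}, $X$ is a summand of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $X$ be any object. By Theorem \ref{thm:skew}, $\gen{\Phi X}$ is generated by geometric modules. They lie in $\cE$, so they are the images of curve objects $X_j$. Lemma \ref{lem:transfer} gives $\gen X=\gen{\bigoplus X_j}$. This proves the first statement. For the second, take for $X$ the object which represents the injective envelope of $H$.
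\end{proof}

When $O=\emptyset$, it follows that the definable subcategories of $D(\cF)$ are classified by those data of Theorem \ref{thm:closed} in which no word of $Y$ stops inside a triangle.

\section{Non-geometric objects}\label{sec:exotic}
In this section, we prove Theorem \ref{thm:D}. The construction is modelled on a classical fact about crossed products: functions on an ergodic system give representations which do not come from any orbit.

A {\em free pair} consists of two distinct closed walks $a$ and $b$ in $Q$, of the same length and based at the same vertex, such that all their concatenations are words.

\begin{lemma}\label{lem:free}
A free pair exists for a non-domestic string algebra. It also exists for the category $\Lambda$ of Section \ref{sec:fukaya} if $\chi(S)-\frac12\#O<0$.
\end{lemma}
\begin{proof}
For a finite-dimensional string algebra, words are the paths in a finite directed graph whose vertices are the oriented words of a fixed large length. If there are infinitely many periodic words, some strongly connected component contains two different cycles. We obtain closed paths $p,q$ at one vertex with $pq\neq qp$, and we take $a=pq$ and $b=qp$.

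In the second case $\chi(\tilde S)<0$. After removing trees, the graph dual to the triangulation is connected of rank at least two. So any oriented edge can be reached from any other without backtracking. The grading assigns an integer to each closed non-backtracking path. This degree is additive and changes sign under reversal, and paths of degree zero lift to closed walks in $Q$. If all degrees vanish, we argue as before. Otherwise, there are closed paths $p,q$ at one oriented edge whose degrees have opposite signs. Choose $m,n>0$ such that $p^mq^n$ has degree zero. Then $p^mq^n$ and $q^np^m$ form a free pair. They are distinct because $p$ and $q$ are not positive powers of a common path.
\end{proof}

\begin{thm}\label{thm:exotic}
If $\Lambda$ has a free pair, then $\Lambda G$ has an indecomposable pure-injective module with no geometric pure submodule. No word in its support has a stop.
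\end{thm}
\begin{proof}
\textbf{Step 1. A Sturmian set of words.} We may assume that $a<b$ as segments of rays, both when they are read from the left end and when they are read from the right end. Indeed, arrange the first inequality, and replace $(a,b)$ by $(ab,ba)$ if the second fails.

Fix an irrational $\rho\in(0,1)$. For $r\in[0,1)$, let $x_r^+$ be the concatenation whose $n$-th block, $n\in\Z$, is $a$ if $r+n\rho\in[0,1-\rho)$ modulo $1$, and $b$ otherwise. Its base point is the left end of block $0$. For $r\in(0,1]$, define $x_r^-$ in the same way using $(0,1-\rho]$. These pointed words form a compact set $K$. Let $Y$ be obtained from $K$ by changing base points and applying $G$. It is closed, and none of its words has a periodic tail.

As $r$ increases, the right ray of $x_r^\pm$ strictly increases and the left ray strictly decreases. To see this for $r<r'$, consider the first block, on the relevant side, at which the two codings differ. So two words of $K$ with different parameters are incomparable. If $x_r^+\neq x_r^-$, we call them {\em twins}. Twins differ only in two consecutive blocks, where $x_r^+$ has $ba$ and $x_r^-$ has $ab$. Thus $x_r^+>x_r^-$ if the base point is to the left of these blocks, and $x_r^+<x_r^-$ if it is to their right. They are incomparable if the base point is between the two blocks.

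The set $Y$ is a finite union of closed pieces, each a translate of a part of $K$. One of them has non-empty interior, and hence so does $K$. Choose a window $U$ with $\emptyset\neq U\cap Y\subseteq K$.

\textbf{Step 2. A module of functions.} Let $M$ be the space of locally constant functions $Y\to k$. It is graded by the vertex of the base point. An arrow acts by moving the base point along that arrow, and by zero where this is impossible. For every window $U'$, the space $F_{U'}(M)$ consists of the locally constant functions on $U'\cap Y$. So $Y(M)=Y$. Let $\xi\in F_U(M)$ be the constant function $1$.

We claim that for each $y\in Y$ and each homomorphism $h:M\to\ov M(y)$, the vector
$$h(\xi)\in F_U(\ov M(y))=\prod_{(y,i)\in U}k$$
is zero or has infinite support.

We regard the coordinate $\mu_i$ of $h$ as a finitely additive measure on $Y$. The entries of $h(\xi)$ are then $\mu_i(U)$. Since $\mu_i$ kills $p^-$ for each initial segment $p$ of a ray of $(y,i)$, it is supported on the pointed words $x\geq(y,i)$. Since $h$ is a homomorphism, moving the base point from $i$ to $j$ identifies $\mu_i$ with $\mu_j$ on the set of words that agree with $y$ between $i$ and $j$.

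Suppose that $h(\xi)$ has finite support, and let $(y,i_0)\in U$. This pointed word lies in $K$. Let $i_n$ be the vertex $n$ blocks to the right of $i_0$. An irrational rotation is minimal, so $(y,i_n)\in U$ for infinitely many positive and infinitely many negative $n$. For these $n$, Step 1 shows that $\mu_{i_n}|_U$ is supported on $(y,i_n)$ and, possibly, a larger twin. Its mass $c$ at $(y,i_n)$ does not depend on $n$. On a half-line of values of $n$ there is no larger twin, and there $\mu_{i_n}(U)=c$. Hence $c=0$.

If $\mu_{i_0}(U)\neq0$, then $(y,i_0)$ has a larger twin in $U$ of mass $d\neq0$. Move the base point away from the two blocks where the twins differ. The mass remains $d$, and eventually one twin lies in $U$ exactly when the other does. So $\mu_{i_n}(U)=d$ for infinitely many $n$, a contradiction. This proves the claim.

\textbf{Step 3. An indecomposable module.} We work in the Grothendieck category attached to $\gen M\subseteq\Mod\Lambda$ by (D3). The element $\xi$ is a nonzero map from a finitely presented object to $M$. Its image has a simple quotient $T$. The injective envelope $E$ of $T$ is an indecomposable pure-injective module in $\gen M$.

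Suppose that $T$ embeds in a geometric module of $\gen M$. This module is $N(y)=M(y)$ for some $y\in Y$. The composite $\im\xi\to T\to M(y)$ extends to a map from $M$ to the pure-injective envelope of $M(y)$. The inclusion $M(y)\subseteq\ov M(y)$ extends to this envelope. Together they give a map $M\to\ov M(y)$ which sends $\xi$ to a nonzero element of $F_U(M(y))$. This contradicts Step 2. Since $\iota M\cong M$, the same conclusion holds for $\iota T$.

Now $\Res\Ind E=\bigoplus_{g\in G}gE$, so $\Ind E$ has an indecomposable pure-injective summand $E'$. A geometric pure submodule of $E'$ would give a geometric pure $\Lambda$-submodule of $\bigoplus gE$. This submodule would contain a copy of some $gT$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The first statement follows from Lemma \ref{lem:free} and Theorem \ref{thm:exotic}. For the second, the module $E'$ lies in $\cE$, so $E'=\Phi X$ for an indecomposable object $X$. The map from $X$ to its pure-injective envelope splits after applying $\Phi$. It therefore splits by Proposition \ref{prop:phi}, and $X$ is pure-injective. Since $\Phi$ preserves pure embeddings, no curve object is a pure subobject of $X$.
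\end{proof}

\section{Decidability}\label{sec:decide}
In this section, we prove Theorem \ref{thm:C}. Let $k$ be recursive and let $R=\Lambda G$ be finite-dimensional. Given coherent functors $F$ and $F'$, a {\em witness} is a module $M$ with $F(M)\neq0$ and $F'(M)=0$. We will show that a geometric witness can be replaced by one with a finite description.

\subsection{Patterns}
Represent $F$ by a triple $(C,D,\tau)$ as in Lemma \ref{lem:ideal}. After adding summands, we may assume that $C=\Ind C_0$ and $D=\Ind D_0$. Then $\tau$ consists of linear forms $\tau_g$ on $\Hom_\Lambda(gC_0,D_0)$, for $g\in G$. We have $F(N)\neq0$ if and only if
\begin{equation}\label{eq:tau}
\sum_{g\in G}\tau_g(h\,g\,f)\neq0
\end{equation}
for some $\Lambda$-linear maps $f:C_0\to N$ and $h:N\to D_0$. By exhaustive search, we can decompose $C_0$ and $D_0$ explicitly into string and band modules.

Let $y$ be non-periodic. Consider a finite overlap of $y$ with a summand of $gC_0$ lying above it, and a finite overlap with a summand of $D_0$ lying below it. Suppose that they share a vertex of $y$. This vertex determines a finite overlap of the two summands. By Lemma \ref{lem:graph}, composites of maps on the first two overlaps span all maps on the third. We call the pair of overlaps an {\em $F$-pattern} in $y$ if $\tau_g$ is nonzero on these maps. By the proof of Lemma \ref{lem:finite}, it is enough to test \eqref{eq:tau} on maps supported on single finite overlaps. Hence
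\begin{equation}\label{eq:pattern}
F(\Ind N(y))\neq0\iff\text{$y$ or $\iota y$ contains an $F$-pattern.}
\end{equation}

A pattern is visible in the union of its two overlaps together with the next symbol at each end. These finite sequences form a regular language, which can be computed from $F$. Indeed, a nondeterministic automaton guesses where each overlap begins and ends, and remembers the current vertices in the finite or cyclic words of the two summands. It checks the order relations at the four ends, and the condition on $\tau_g$ at a common vertex.

Now let $y$ be symmetric with fixed vertex $o$. Let $W$ be a finite symmetric interval which contains all finite overlaps with summands of the $gC_0$ and $gD_0$ that pass through $o$, and all finite overlaps with these summands that meet one of them. If $f$ and $h$ are supported on single overlaps and both $hf$ and $h\iota f$ are nonzero, then one of the overlaps passes through $o$. So both lie in $W$. For every other pair, \eqref{eq:tau} has at most one nonzero term. We obtain the following criterion.
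\begin{itemize}
\item[$(*)$] $F(N(y,V))\neq0$ if and only if \eqref{eq:tau} holds for two maps supported in $W$, or $y$ has an $F$-pattern which is not contained in $W$.
\end{itemize}

\begin{lemma}\label{lem:pump}
Consider the modules $\Ind N(y)$ and $N(y,V)$ with $y$ non-periodic.
\begin{enumerate}
\item If all tails of $y$ are periodic, one can decide whether such a module is a witness.
\item If one of these modules is a witness, then there is a witness among them whose tails are all periodic.
\end{enumerate}
\end{lemma}
\begin{proof}
One can decide whether an eventually periodic sequence has a factor in a given regular language which is not contained in a given finite interval. So (1) follows from \eqref{eq:pattern} and $(*)$.

For (2), take a non-periodic tail of $y$. Fix a finite interval $W'$ which contains the data showing that $F$ is nonzero. In the symmetric case, let it also contain the intervals $W$ for $F$ and $F'$, together with their neighbouring symbols. Then no $F'$-pattern of $y$ or $\iota y$ reaches beyond $W'$.

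Read $y$ in the direction of the tail. Define the {\em state} at a vertex to consist of two pieces of data. The first is the set of states which the automata for $F'$, run on $y$ and on $\iota y$, can have there after starting at any earlier vertex. The second is the list of the last $d$ arrows, where $d\geq2$ bounds the lengths of the generators of $I$. Let $s$ be the number of possible states.

Enlarge $W'$ so that it has no period at most $s$. Beyond $W'$, there are two vertices at distance at most $s$ with the same state. Replace the rest of the tail by infinitely many copies of the segment between them. The result is a word which still contains $W'$. It is not periodic, since its period would be at most $s$. All states on the new tail already occurred beyond $W'$, so no $F'$-pattern ends there.

For $\Ind N(y)$, we treat the tails one after the other and apply \eqref{eq:pattern}. For symmetric $y$, we change both tails symmetrically. Since $y$ had no periodic tail, all overlaps through $o$ were finite. They are unchanged, as are the overlaps meeting them. Every pattern not contained in $W$ thus lies on one side of $o$, and the previous paragraph applies to it. We conclude by $(*)$.
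\end{proof}

\subsection{The decision procedure}
\begin{proof}[Proof of Theorem \ref{thm:C}]
We first consider $R=\Lambda G$. By the Baur--Monk theorem \cite{Pre88}, each sentence about $R$-modules is equivalent to a Boolean combination of statements $\#F(M)\geq n$ with $F$ coherent. Such a combination can be found by enumerating proofs. Since $k$ is infinite, these statements reduce to $F(M)\neq0$. Coherent functors commute with direct sums. So it suffices to decide whether a given pair $(F,F')$ has a witness.

If there is no witness, an enumeration of proofs establishes this. If there is one, then by Theorem \ref{thm:skew} the definable subcategory $\{F'=0\}$ contains a geometric witness. If its word is not periodic, Lemma \ref{lem:pump} shows that we find a witness by enumerating the non-periodic words whose tails are all periodic.

For each periodic word $b$, the functor $N(b,-)$ is given by explicit matrices. So the existence of a witness in its image is a first-order question about modules over $k\Z$ or $kD_\infty$. These modules are quadruples of subspaces of a finitely axiomatizable kind. For an automorphism of $V$, we take the two axes, the diagonal, and its graph in $V\oplus V$. For two involutions, we take their four eigenspaces. The theory of quadruples over $k$ is decidable by \cite{Bau80}. Thus we find a periodic witness, if there is one, by enumerating the words $b$. Running the three searches in parallel gives a decision procedure.

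Decidability is invariant under Morita equivalence of finite-dimensional algebras. So we have proved the theorem for string and skew-gentle algebras.

Finally, let $A$ be special biserial, and let $P_1,\dots,P_r$ be its non-uniserial indecomposable projective-injective modules. The quotient of $A$ by their socles is a string algebra. Every $A$-module is the direct sum of a module over this quotient and of copies of the $P_j$. So we test the $P_j$ and apply the procedure above to the quotient.
\end{proof}

\end{document}
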